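\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\Ha}{\mathcal H}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Boxing Inequalities for Hausdorff Content and Anisotropic Minkowski Content}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how the constants in boxing inequalities grow with the dimension. First, for every real $s\in[1,n]$, we show that a compact set $X\subseteq\R^n$ can be deformed into a polyhedron of dimension less than $s$ while sweeping out at most $cs^5$ times its own $s$-dimensional Hausdorff content (or arbitrarily little, if that content is zero). Here $c$ is absolute. For Banach spaces, an exponential bound was conjectured by Avvakumov and Nabutovsky.

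We then prove that the optimal constant in Gustin's original boxing inequality, normalized by the volume of the $(n-1)$-dimensional unit ball, is of exact order $\log n$.

Finally, for every symmetric convex body $C$, we bound the Hausdorff content of a domain in the norm of $C$ by the $C$-anisotropic Minkowski content of its boundary, with a constant polynomial in $n$.
\end{abstract}

\section*{Introduction}

This paper concerns \emph{boxing inequalities}, which bound the $s$-dimensional size of a region by the $s$-dimensional size of its boundary.

Let $S\subseteq\R^n$ be compact, and let $C$ be an origin-symmetric convex body with nonempty interior. One way to measure $S$ is through its tubular neighborhoods:
\[
\mathcal M^s_{r,C}(S):=\frac{\lambda^n(S\oplus rC)}{\omega_{n-s}r^{n-s}},\qquad r>0.
\]
If $S$ is $k$-rectifiable and $C$ is the Euclidean ball, then $\mathcal M^k_{r,C}(S)\to\Ha^k(S)$ as $r\to0_+$ \cite[Theorem 3.2.39]{Fe}. For general $C$, Fry\v s \cite{Fr} identified the limit, the \emph{$C$-anisotropic Minkowski content}, as
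\begin{equation}\label{frys}
\mathcal M^k_C(S)=\frac1{\omega_{n-k}}\int_S\Ha^{n-k}\big(P_{(\mathrm T^k_xS)^\perp}(C)\big)\dd\Ha^k(x).
\end{equation}
He extended this to countably rectifiable sets under the AFP-condition of Ambrosio, Fusco and Pallara \cite[Theorem 2.104]{AFP}. That condition asks for a measure $\mu\ll\Ha^k$ with
\begin{equation}\label{afp}
\mu\big(B(x,r)\big)\ge\gamma r^k
\end{equation}
for all $x\in S$ and all small $r$.

A second way to measure $S$ is through coverings. The \emph{Hausdorff content} $\HC^s_C(S)$ is the infimum of $\sum_ir_i^s$ over all coverings of $S$ by sets $x_i+r_iC$. We omit $C$ when it is the Euclidean ball.

\medskip
Gustin \cite{Gu} proved that every bounded open set $E\subseteq\R^n$ with smooth boundary satisfies
\begin{equation}\label{gustin}
\omega_{n-1}\HC^{n-1}(E)\le g_n\,\Ha^{n-1}(\partial E).
\end{equation}
We write $g_n$ for the least admissible constant. The standard proof uses a covering theorem and loses a factor exponential in $n$.

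More recently, Avvakumov and Nabutovsky \cite{AN}, building on \cite{LLNR}, extended the inequality to all dimensions and codimensions. They showed that a compact subset $X$ of a Banach space with $\HC^s(X)>0$ can be deformed into a complex of dimension $\lceil s\rceil-1$ within a set $Y$ such that
\begin{equation}\label{an}
\HC^s(Y)\le c(s)\,\HC^s(X).
\end{equation}
They conjectured that $c(s)$ can be chosen to grow at most exponentially \cite[Conjecture 1.6(2)]{AN}.

\medskip
In this paper we show that in Euclidean spaces the growth is only polynomial: \eqref{an} holds with
\[
c(s)=c\,s^5,
\]
whatever the ambient dimension (Theorem \ref{main}). We do not treat general Banach spaces, and, unlike \cite{AN}, we do not bound the individual trajectories of the deformation.

We further determine the order of Gustin's constant (Theorem \ref{log}):
\[
c^{-1}\log n\le g_n\le c\log n .
\]
In particular, $c(s)$ cannot be chosen independent of $s$.

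Finally, for every $C$, every bounded open $E$, every $s\in[1,n-1]$ and every $r>0$, we prove (Theorem \ref{aniso})
\[
\lambda^n(C)\,\HC^s_C(\overline E)\le c\,sn\log^2(2n)\;\omega_{n-s}\mathcal M^s_{r,C}(\partial E).
\]

The first and third results rest on the same principle: the set of points at which \eqref{afp} holds for \emph{at least one} radius can be covered with only a polynomial loss. The classical lemma of Cartan loses the factor $2^k$ here.

\medskip
Section \ref{s1} fixes notation and states the results we quote. Section \ref{s2} proves the covering estimates. Section \ref{s3} constructs the deformation, Section \ref{s4} treats Gustin's constant, and Section \ref{s5} treats general convex bodies.

\section{Preliminaries}\label{s1}

\subsection{Notation}

Throughout, $n\ge2$, $s\in[1,n]$ and $q:=1+1/s$, so that $q^s\le e$. The letter $c$ denotes positive absolute constants that may change from line to line. We write $\lambda^n$ for Lebesgue measure, $\omega_s:=\pi^{s/2}/\Gamma(s/2+1)$, and $|\mu|$ for the total mass of a measure $\mu$. The trace of a quadratic form on a subspace $T$ is $\tr_T$.

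The body $C$ is always origin-symmetric with nonempty interior. A \emph{ball} is a set $B_C(x,r):=x+r\operatorname{int}(C)$, and $qB$ is the ball concentric with $B$ and $q$ times as large. Without a subscript, balls and contents are Euclidean.

\begin{definition}
A \emph{weighted covering} of $A\subseteq\R^n$ is a Borel measure $\eta$ on $\R^n\times(0,\infty)$ such that
\[
\eta\{(y,r):x\in B_C(y,r)\}\ge1,\qquad x\in A.
\]
Its \emph{cost} is $\int r^s\dd\eta$. The \emph{weighted content} $\W^s_C(A)$ is the infimum of the costs.
\end{definition}

\begin{rem}\label{finite}
For compact $A$ it suffices to use finitely many balls $B_i$ with weights $w_i$, where $\sum_iw_i\chi_{B_i}\ge1$ on $A$. Indeed, enlarge each ball slightly to a member of a fixed countable family, multiply the weights by $1+\varepsilon$, and use compactness.
\end{rem}

We shall use Huisken's kernel \cite{Hu} in dimension $s$,
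\[
\rho_t(x):=(4\pi t)^{-s/2}e^{-|x|^2/4t},\qquad x\in\R^n,\ t>0.
\]

\begin{lemma}\label{kernel}
\begin{enumerate}
\item[(i)] If $T\subseteq\R^n$ is a subspace of dimension $k\ge s$, then $\partial_t\rho_t\ge\tr_TD^2\rho_t$.
\item[(ii)] If $\int\rho_t(x-y)\dd m(y,t)\ge1$ for all $x\in A$, then $\omega_s\W^s(A)\le|m|$.
\item[(iii)] If $(\rho_t*\mu)(x)\ge1$, then $\mu(B(x,r))\ge\omega_sr^s$ for some $r>0$.
\item[(iv)] If $t\le t'\le qt$, then $\rho_t\le\sqrt e\,\rho_{t'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Differentiation gives
\[
\partial_t\rho_t-\tr_TD^2\rho_t=\Big(\frac{k-s}{2t}+\frac{|P_{T^\perp}x|^2}{4t^2}\Big)\rho_t,
\]
which is (i). With $p_t(r):=\frac r{2t}(4\pi t)^{-s/2}e^{-r^2/4t}$, we have
\[
\rho_t=\int_0^\infty\chi_{B(0,r)}\,p_t(r)\dd r,\qquad\int_0^\infty\omega_sr^sp_t(r)\dd r=1.
\]
This gives (ii) and (iii). Item (iv) follows from $q^{s/2}\le\sqrt e$.
\end{proof}

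\subsection{Geometric Measure Theory and Morse Theory}

\begin{theorem}[{\cite[\S8.1]{Il}; see also \cite[\S2]{Sc} and \cite{To}}]\label{brakke}
Let $E\subseteq\R^n$ be bounded and open with smooth boundary, and let $s=n-1$. There are measures $\mu_t$, $t\ge0$, with $\mu_0=\Ha^{n-1}|_{\partial E}$ and $|\mu_t|\le|\mu_0|$, which have the following properties.
\begin{enumerate}
\item[(i)] For a.a.\ $t$, the measure $\mu_t$ is integer $(n-1)$-rectifiable. If $T$ denotes its tangent plane, then for all nonnegative $\varphi\in\mathcal C^\infty_c(\R^{n+1})$ and $t_1>0$,
\[
\int\varphi(\cdot,t_1)\dd\mu_{t_1}\le\int\varphi(\cdot,0)\dd\mu_0+\int_0^{t_1}\!\!\int(\partial_t\varphi-\tr_TD^2\varphi)\dd\mu_t\dd t .
\]
\item[(ii)] For all $x\in\R^n$ and $\tau>0$, the function $t\mapsto(\rho_{\tau-t}*\mu_t)(x)$ is nonincreasing on $[0,\tau)$.
\item[(iii)] There are integer-valued functions $f_t\in BV(\R^n)$, continuous in $L^1$ with respect to $t$, such that $f_0=\chi_E$ and $|Df_t|\le\mu_t$.
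\end{enumerate}
\end{theorem}

This is Ilmanen's weak mean curvature flow. Item (i) is Brakke's inequality with the term $-\varphi|H|^2$ dropped, and (ii) is Huisken's monotonicity formula. The function $f_t$ is $\chi_E$ minus the projection to $\R^n$ of the suitably oriented part of Ilmanen's undercurrent that lies before time $t$.

\begin{theorem}[\cite{Br}]\label{morse}
Let $f$ be a smooth function without critical points on a manifold $M$ with boundary. Suppose that $\{f\le0\}$ is compact and that the critical points of $f|_{\partial M}$ are nondegenerate and do not lie in $\{f=0\}$. Then $\{f\le0\}$ has the homotopy type of a finite CW complex. This complex has one $i$-cell for each critical point of $f|_{\partial M}$ in $\{f<0\}$ of index $i$ at which $f$ increases in the inward direction.
\end{theorem}

\subsection{Convex Bodies}

\begin{theorem}[\cite{DF,LS}]\label{iso}
Let a convex body of diameter $D$ in some norm be partitioned into measurable sets $S_1,S_2,S_3$, where $S_1$ and $S_2$ have distance at least $d$ in that norm. Then
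\[
\lambda^n(S_3)\ge\frac dD\min\{\lambda^n(S_1),\lambda^n(S_2)\}.
\]
\end{theorem}

\begin{theorem}[\cite{Ro}]\label{rogers}
A compact set $A\subseteq\R^n$ can be covered by at most $cn^2\lambda^n(A\oplus B(0,r))/(\omega_nr^n)$ Euclidean balls of radius $r$.
\end{theorem}

This follows by averaging over the translates of Rogers's covering of $\R^n$.

\begin{theorem}[\cite{Si}]\label{sidak}
The standard Gaussian measure of an intersection of finitely many origin-symmetric slabs is at least the product of their measures.
\end{theorem}

\section{Weighted Content and Hausdorff Content}\label{s2}

\subsection{The AFP Inequality at One Radius}

The selection rule in the next proof follows C\'ordoba and Fefferman \cite{CF}. The counting of scales follows Stein and Str\"omberg \cite{SS}.

\begin{lemma}\label{cartan}
Let $\mu$ be a finite Borel measure, and let $A$ be the set of all $x$ such that $\mu(B_C(x,r))\ge r^s$ for some $r>0$. Then
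\[
\W^s_C(A)\le c\,s\log(2s)\,|\mu|.
\]
\end{lemma}

\begin{proof}
Put $r_j:=q^j$, $j\in\mathbb Z$. Call a ball of radius $r_j$ \emph{heavy} if its measure is at least $r_j^s/e$. Every point of $A$ is the center of a heavy ball, and the radii of heavy balls are bounded.

We go through these radii in decreasing order. At stage $j$, we keep selecting heavy balls of radius $r_j$ whose part outside all previously selected balls has measure at least $r_j^s/(2e)$. Each stage terminates, and the $s$-th powers of the selected radii sum to at most $2e|\mu|$.

Let $R(y)$ be the radius of the first selected ball containing $y$, and put $R(y):=0$ if there is none. Define
\[
\mu_j:=\mu|_{\{r_j\le R<sr_j\}}.
\]
Each $y$ belongs to at most $1+2s\log s$ of the sets $\{r_j\le R<sr_j\}$. Hence $\sum_j|\mu_j|\le cs\log(2s)|\mu|$.

Let $B_C(x,r_j)$ be heavy. Since stage $j$ terminated, the points $y$ of this ball with $R(y)\ge r_j$ have measure at least $r_j^s/(2e)$. If one of them satisfies $R(y)\ge sr_j$, then $x\in qB$ for a selected ball $B$. Otherwise $\mu_j(B_C(x,r_j))\ge r_j^s/(2e)$.

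We therefore obtain a weighted covering of $A$ by taking the balls $qB$, for $B$ selected, with weight $1$, and the balls $B_C(y,r_j)$ with weight $2er_j^{-s}\dd\mu_j(y)$. Its cost is at most $2e^2|\mu|+2e\sum_j|\mu_j|$.
\end{proof}

\subsection{From Weighted to Ordinary Coverings}

We begin with a classical estimate, compare \cite[2.10.24]{Fe}.

\begin{lemma}\label{three}
If finitely many balls $B_i$ with radii $r_i$ and weights $w_i$ form a weighted covering of $A$, then $\HC^s_C(A)\le3^s\sum_iw_ir_i^s$.
\end{lemma}

\begin{proof}
We may assume that $Nw_i\in\mathbb N$ for some $N\in\mathbb N$. Take $Nw_i$ copies of $B_i$, so that $A$ is covered at least $N$ times. By Vitali's lemma, there is a disjoint subfamily whose triples cover $A$. After its removal, $A$ is still covered at least $N-1$ times. Repeat this $N$ times and keep the cheapest subfamily.
\end{proof}

We now remove the exponential factor. The plan of choosing balls at random and then covering the remainder goes back to Rogers \cite{Ro}. The Gaussian change of measure in case (ii) comes from margin bounds in learning theory \cite{LST}. A related rounding result for balls of one radius, with a loss logarithmic in the total weight, appears in \cite{AHMW}.

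\begin{proposition}\label{round}
Let $A\subseteq\R^n$ be compact. Then
\begin{enumerate}
\item[(i)] $\HC^s_C(A)\le cn\log(2s)\,\W^s_C(A)$,
\item[(ii)] $\HC^s(A)\le cs^3\,\W^s(A)$,
\item[(iii)] $\HC^{n-1}(A)\le c\log n\,\W^{n-1}(A)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Remark \ref{finite}, consider a finite weighted covering by balls $B_i$ with centers $y_i$, radii $r_i$ and weights $w_i\le1$. We may assume that
\begin{equation}\label{light}
\sum_{B_i\subseteq B}w_ir_i^s\le r^s\qquad\text{for every ball $B$ of radius $r$.}
\end{equation}
Indeed, if \eqref{light} fails for $B$, replace all the balls in the sum by $B$ with weight $1$. This lowers both the cost and the number of balls, so the process ends. Let $\Gamma:=\sum_iw_ir_i^s$.

For $x\in A$, let $r(x)$ be the largest radius such that the balls containing $x$ with $r_i\ge r(x)$ have total weight at least $1/2$. Then those with $r_i\le r(x)$ also have total weight at least $1/2$.

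Fix $\theta\ge1$, and let $N_i$ be independent Poisson variables with means $\theta w_i$. Choose the ball $qB_i$ whenever $N_i\ge1$. The expected cost of the chosen balls is at most $e\theta\Gamma$. Let $L$ be the part of $A$ which they leave uncovered.

Call a set $U$ \emph{$j$-bad} if it contains a point $x\in L$ with $r(x)\ge r_j$. The balls $B_j$ that are $j$-bad, with weights $2w_j$, form a weighted covering of $L$. By Lemma \ref{three}, we obtain $\HC^s_C(A)\le(e\theta+2)\Gamma$ as soon as
\begin{equation}\label{goal}
\Prb(B_j\text{ is $j$-bad})\le3^{-s}\qquad\text{for all }j.
\end{equation}
We also note that
\begin{equation}\label{cell}
\Prb(U\text{ is $j$-bad})\le e^{-\theta/2}\qquad\text{if $U$ has diameter at most $r_j/s$.}
\end{equation}
To see this, fix $x\in U\cap A$ with $r(x)\ge r_j$; if there is none, the probability is zero. Every $B_i\ni x$ with $r_i\ge r_j$ satisfies $U\subseteq qB_i$, and these balls have total weight at least $1/2$.

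\medskip
\emph{Case (i).} By a volume comparison, $B_j$ is a union of at most $(5s)^n$ sets of diameter at most $r_j/s$. Thus \eqref{cell} gives \eqref{goal} with $\theta=2n\log(15s)$.

\medskip
\emph{Case (ii).} Take $\theta=1400s^3$. After a similarity, $B_j=B(0,1)$. Let $I$ be the set of all $i$ with $r_i\ge1$ and $B_i\cap B_j\ne\emptyset$. For $i\in I$ we have $|y_i|\le2r_i$. By \eqref{light}, the indices $i\in I$ with $2^l\le r_i<2^{l+1}$ have total weight at most $6^s$. Putting $\pi_i:=e^{-10sr_i^2}$, we get
\begin{equation}\label{pi}
\sum_{i\in I}w_i\pi_i\le6^s\sum_{l\ge0}e^{-10s4^l}\le e^{-7s}.
\end{equation}

For $x\in B_j$, define the vectors $\hat x:=(x,|x|^2)$ and $\hat y_i:=(-2y_i,1)$ in $\R^{n+1}$. They satisfy
\[
|x-y_i|^2=\hat x\cdot\hat y_i+|y_i|^2,\qquad|\hat x|^2\le2,\qquad|\hat y_i|^2\le17r_i^2.
\]
For $z\in\R^{n+1}$, let
\[
I(z):=\{i\in I:z\cdot\hat y_i+|y_i|^2<r_i^2\}.
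\]
Let $\gamma_a$ be the Gaussian measure on $\R^{n+1}$ with mean $a$ and covariance $\sigma^2\mathrm{Id}$, where $\sigma^{-2}=85s^3$. If $x\in B_i$, then $\gamma_{\hat x}\{z:i\in I(z)\}\ge1/2$. If $x\notin qB_i$, then $|x-y_i|^2-r_i^2\ge2r_i^2/s$, and so
\[
\gamma_{\hat x}\{z:i\in I(z)\}\le\exp\Big(-\frac{2r_i^2}{17s^2\sigma^2}\Big)=\pi_i .
\]

Consider the random variables
\[
Z:=\int\exp\Big(\sum_{i\in I(z)}\big(\tfrac12\theta w_i-N_i\big)\Big)\dd\gamma_0(z),\qquad Z':=\sum_{i\in I}N_i\pi_i .
\]
Since $\E e^{-N_i}\le e^{-\theta w_i/2}$, we have $\E Z\le1$. By \eqref{pi}, $\E Z'\le\theta e^{-7s}$.

Suppose that some $x\in B_j\cap L$ has $r(x)\ge1$. Then $x\notin qB_i$ whenever $N_i\ge1$. We change the measure from $\gamma_0$ to $\gamma_{\hat x}$ and apply Jensen's inequality:
\[
\log Z\ge\int\sum_{i\in I(z)}\big(\tfrac12\theta w_i-N_i\big)\dd\gamma_{\hat x}(z)-\frac{|\hat x|^2}{2\sigma^2}\ge\frac\theta8-Z'-85s^3 .
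\]
Hence $Z'\ge\theta/16$ or $\log Z\ge2s^3$. By Markov's inequality, the probability that $B_j$ is $j$-bad is at most $16e^{-7s}+e^{-2s^3}\le3^{-s}$. This is \eqref{goal}.

\medskip
\emph{Case (iii).} Let $s=n-1$ and $\theta=10\log n$. Here we cover $L$ in a different way. Let $\mathcal D_j$ consist of the half-open dyadic cubes that meet $B_j$ and have the side length $\ell_j$ determined by $r_j/2<n^{3/2}\ell_j\le r_j$. These cubes have diameter at most $r_j/n$, so that
\[
\sum_{Q\in\mathcal D_j}\ell(Q)^s\le\frac{e\omega_nr_j^n}{\ell_j}\le2en^{3/2}\omega_nr_j^s .
\]
For each $j$, give the weight $2w_j$ to every $j$-bad cube of $\mathcal D_j$. Let $w(Q)$ be the total weight of $Q$, and $w^+(Q)$ the total weight of the cubes strictly containing $Q$. Then $\sum_Qw(Q)\chi_Q\ge1$ on $L$. By \eqref{cell},
\[
\E\sum_Qw(Q)\ell(Q)^s\le cn^{-7/2}\omega_n\Gamma .
\]

Take $u$ uniformly distributed in $(0,1)$, and keep the cubes with $w^+(Q)<u\le w^+(Q)+w(Q)$. Any two dyadic cubes are nested or disjoint, so the kept cubes cover $L$. Each $Q$ is kept with probability at most $w(Q)$. Finally, Theorem \ref{rogers} with $r=\ell(Q)/n$ gives $\HC^s(Q)\le cn^3\ell(Q)^s/\omega_n$. Therefore $\E\,\HC^s(L)\le c\Gamma$, which proves (iii).
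\end{proof}

\section{The Boxing Inequality for Compact Sets}\label{s3}

We replace the balls of a covering by kernels and let them spread in time. By Lemma \ref{kernel}(i), the superlevel sets of their sum are barriers for mean curvature flow in the sense of \cite{AS}. No flow is needed, however. We only use an index estimate of the kind familiar from $p$-convex domains \cite{Sh}.

\begin{theorem}\label{main}
Let $X\subseteq\R^n$ be nonempty and compact, let $s\in[1,n]$, and let $h>\HC^s(X)$. Then there are a compact set $Y\supseteq X$ and a polyhedron $P\subseteq Y$ of dimension at most $\lceil s\rceil-1$ such that the inclusion $X\to Y$ is homotopic in $Y$ to a map into $P$, and
\[
\HC^s(Y)\le cs^5h,\qquad Y\subseteq X\oplus B(0,2h^{1/s}).
\]
\end{theorem}

\begin{proof}
Cover $X$ by finitely many balls $B(y_i,r_i)$, each meeting $X$, with $\sum_ir_i^s<h$. Put
\[
t_i:=\frac{r_i^2}{2s},\qquad a_i:=\Big(\frac{2\pi er_i^2}s\Big)^{s/2},\qquad G(x,\tau):=\sum_ia_i\rho_{t_i+\tau}(x-y_i),
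\]
where $\tau>-\delta$ and $\delta:=\min_it_i/2$. At $\tau=0$, the $i$-th term exceeds $1$ on $B(y_i,r_i)$. Thus $X$ is contained in the open set
\[
\Omega:=\{x:G(x,\tau)>1\text{ for some }\tau\ge0\}.
\]
Maximizing each term over the time variable gives
\begin{equation}\label{riesz}
G(x,\tau)\le\sum_i\frac{r_i^s}{|x-y_i|^s}.
\end{equation}
So every point of $\Omega$ lies within $h^{1/s}$ of some $y_i$, and $\Omega\subseteq X\oplus B(0,2h^{1/s})$.

\medskip
\emph{Step 1: the size of $\Omega$.} Let $\mu:=\sum_ia_i\delta_{y_i}$. By Stirling's formula, $|\mu|\le c\sqrt s\,\omega_sh$. Let $J:=\lceil\log(s+1)/\log q\rceil$, so that $J\le cs\log(2s)$.

Fix $\tau\ge0$. If $t_i\le\tau/s$, then $\rho_{t_i+\tau}\le\sqrt e\,\rho_{q\tau}$ by Lemma \ref{kernel}(iv). Otherwise $t_i\le t_i+\tau<(s+1)t_i$, and so $\rho_{t_i+\tau}\le\sqrt e\,\rho_{q^lt_i}$ for some $l\in\{0,\dots,J\}$. Consequently, each $x\in\Omega$ satisfies at least one of the inequalities
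\[
\sup_{t>0}(\rho_t*\mu)(x)>\frac1{2\sqrt e},\qquad\sum_i\sum_{l=0}^Ja_i\rho_{q^lt_i}(x-y_i)>\frac1{2\sqrt e}.
\]
We apply Lemmata \ref{kernel}(iii) and \ref{cartan} to the first, and Lemma \ref{kernel}(ii) to the second. This yields
\[
\W^s(\Omega)\le cs\log(2s)\frac{|\mu|}{\omega_s}\le cs^{3/2}\log(2s)\,h .
\]
By Proposition \ref{round}(ii), every compact $Y\subseteq\Omega$ satisfies $\HC^s(Y)\le cs^5h$.

\medskip
\emph{Step 2: the deformation.} Let $k:=\lceil s\rceil$. By \eqref{riesz}, there is $R>0$ such that $G\le1/2$ for $|x|\ge R$. Define
\[
\Psi(x,\tau):=\big(-\nabla_xG,\;G-x\cdot\nabla_xG\big)\in\R^{n+1}.
\]
A row operation shows that $|\det D\Psi|=|\partial_\tau G\,\det D^2_xG|$.

By Sard's theorem, there is a regular value $(v,b)$ of $\Psi$ outside the null set $\Psi(\R^n\times\{0\})$ such that
\[
1+|v|R<b<\min_XG(\cdot,0)-|v|R .
\]
Put
\[
F(x,\tau):=G(x,\tau)+v\cdot x,\qquad M:=\{(x,\tau)\in B(0,R)\times(-\delta,\infty):F(x,\tau)\ge b\}.
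\]
Then $X\times\{0\}\subseteq M$, and $G>1$ on $M$. Since $G\to0$ uniformly as $\tau\to\infty$, the set $N:=M\cap\{\tau\ge0\}$ is compact. The projection $p(x,\tau):=x$ maps $N$ into $\Omega$.

The equations $F=b$ and $\nabla_xF=0$ say exactly that $\Psi=(v,b)$. At their solutions we therefore have $\tau\ne0$, $\partial_\tau G\ne0$ and $\det D_x^2G\ne0$. It follows that $M$ is a manifold with boundary and that these solutions are the critical points of $f:=-\tau$ on $\partial M$. Near such a point, $\partial M$ is a graph over the $x$-variables. In these coordinates, the Hessian of $f|_{\partial M}$ at the point is $D^2_xG/\partial_\tau G$, which is nondegenerate.

The function $f$ increases into $M$ precisely when $\partial_\tau G<0$. In this case its index equals the number of positive eigenvalues of $D_x^2G$. By Lemma \ref{kernel}(i), the sum of the $k$ largest eigenvalues is at most $\partial_\tau G<0$. So the index is at most $k-1$.

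By Theorem \ref{morse}, $N$ is homotopy equivalent to a finite complex $P_0$ of dimension at most $k-1$, which we may take to be simplicial. Choose $\alpha\colon N\to P_0$ and $\beta\colon P_0\to N$ with $\beta\circ\alpha$ homotopic to the identity. As $\Omega$ is open, $p\circ\beta$ is homotopic in $\Omega$ to a piecewise linear map $\beta'$. The inclusion of $X$ is then homotopic in $\Omega$ to $x\mapsto\beta'(\alpha(x,0))$. Let $P:=\beta'(P_0)$, and let $Y$ be the union of $P$ and the image of this homotopy.
\end{proof}

In particular, every cycle in $X$ of dimension at least $s$ bounds in $Y$. For domains we obtain the following.

\begin{corollary}\label{domain}
If $E\subseteq\R^n$ is bounded and open and $s\in[1,n-1]$, then
\[
\HC^s(\overline E)\le cs^5\,\HC^s(\partial E).
\]
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to $X=\partial E$. Suppose that $x\in E\setminus Y$. Then the map $z\mapsto(z-x)/|z-x|$ from $\partial E$ to $\mathbb S^{n-1}$ factors through $P$ up to homotopy. Since $\dim P\le n-2$, it is null-homotopic. This contradicts Borsuk's separation criterion, because $x$ lies in a bounded component of $\R^n\setminus\partial E$. Hence $\overline E\subseteq Y$.
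\end{proof}

\section{The Case $s=n-1$}\label{s4}

In this section $s=n-1$.

\subsection{Upper Bound}

Mean curvature flow was used to estimate the volume of fillings in \cite{He,Sc}. We use the area lost by the flow as the weights of a covering.

\begin{lemma}\label{flow}
If $E$ is bounded and open with smooth boundary, then $\omega_s\W^s(E)\le\Ha^s(\partial E)$.
\end{lemma}

\begin{proof}
Take $\mu_t$ and $f_t$ from Theorem \ref{brakke}. Let $\Sigma$ be the closure of the set of pairs $(x,\tau)$, $\tau>0$, such that $\mu_\tau$ has a tangent plane of positive integer multiplicity at $x$. For a.a.\ $\tau$, we have $\operatorname{spt}\mu_\tau\times\{\tau\}\subseteq\Sigma$.

At each such pair, $\liminf_{\varepsilon\to0_+}(\rho_\varepsilon*\mu_\tau)(x)\ge1$. Theorem \ref{brakke}(ii) and continuity give
\begin{equation}\label{dens}
(\rho_{\tau-t}*\mu_t)(x)\ge1,\qquad(x,\tau)\in\Sigma,\quad0\le t<\tau .
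\end{equation}
For $t=0$, this implies $|\mu_0|(4\pi\tau)^{-s/2}e^{-\dist(x,\partial E)^2/4\tau}\ge1$. So $\Sigma$ is compact and meets $\{\tau=0\}$ only over $\partial E$.

For every $x\in E$ there is $\tau>0$ with $(x,\tau)\in\Sigma$. Otherwise some ball $B\subseteq E$ misses the projection of $\Sigma$. Then $f_t$ is constant on $B$ for a.a.\ $t$. Being integer-valued and continuous in $t$, it equals $1$ on $B$ for all $t$. But $\mu_t=0$, and hence $f_t=0$, for a.a.\ large $t$.

For $\varphi\in\mathcal C_c^\infty(\R^{n+1})$, define
\[
m(\varphi):=\int\varphi(\cdot,0)\dd\mu_0+\int_0^\infty\!\!\int(\partial_t\varphi-\tr_TD^2\varphi)\dd\mu_t\dd t .
\]
By Theorem \ref{brakke}(i), $m$ is a nonnegative distribution, and hence a measure. It is supported in the compact set $\Sigma\cup(\partial E\times\{0\})$. Testing with a function equal to $1$ near this set gives $|m|=\Ha^s(\partial E)$.

Let $x\in E$ and $(x,\tau)\in\Sigma$. Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ before $\tau/2-\varepsilon$ and $\zeta=1$ after $\tau/2+\varepsilon$. We test $m$ with $\zeta(t)\rho_t(x-y)$, cut off away from the above compact set. Lemma \ref{kernel}(i) gives
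\[
\int_{\{t>0\}}\rho_t(x-y)\dd m(y,t)\ge\int\zeta'(t)\,(\rho_t*\mu_t)(x)\dd t .
\]
As $t\to\tau/2$, the difference $\rho_t-\rho_{\tau-t}$ tends to $0$ uniformly. By \eqref{dens}, the right-hand side therefore has lower limit at least $1$ as $\varepsilon\to0_+$. Lemma \ref{kernel}(ii) completes the proof.
\end{proof}

\subsection{Lower Bound}

Let
\[
Q:=\{x\in\R^n:\|x\|_1\le n\},\qquad V:=\lambda^n(Q)=\frac{(2n)^n}{n!},\qquad A:=\Ha^s(\partial Q)=\sqrt n\,V.
\]
We show that only balls with radii between
\[
r_-:=n^{-1/100}\qquad\text{and}\qquad r_+:=n^{1/5}
\]
are useful for covering $Q$, and that such balls must overlap considerably. In this subsection, $n$ is assumed to be large. We use the elementary estimates $\omega_n/\omega_s\le\sqrt{2\pi/n}$ and $\omega_sn^s>A\log n$.

Let $\Lambda$ be the probability measure with density $2^{-n}e^{-\|x\|_1}$. By Stirling's formula,
\begin{equation}\label{laplace}
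\lambda^n|_Q\le e\sqrt n\,V\Lambda .
\end{equation}

\begin{lemma}\label{large}
There is a Borel set $D$ such that $\lambda^n(Q\setminus D)\le V/n$ and
\[
\lambda^n\big(D\cap B(y,r)\big)\le n^{-2}\omega_sr^s,\qquad y\in\R^n,\quad r_+\le r\le n .
\]
\end{lemma}

\begin{proof}
Put $\ell:=n^{-3/10}$, $\kappa:=\ell^{-1}\log n$ and $\beta:=(8\kappa^2\ell)^{-1}\le1/2$. Let $\xi$ be Gaussian with mean $\kappa$ and variance $\ell^{-2}$, and define
\[
\psi(u):=\beta\,\E\cos(\xi u)=\beta\cos(\kappa u)e^{-u^2/2\ell^2}.
\]
If $U$ is any Gaussian variable of variance at least $\ell^2$, then
\begin{equation}\label{gs}
|\E\psi(U)|\le\E e^{-\ell^2\xi^2/2}\le e^{-\kappa^2\ell^2/4}\le1/n .
\end{equation}
If instead $U$ has density $e^{-|u|}/2$, then $\E\psi(U)^2\le\beta^2\ell$ and, by Jensen's inequality,
\[
\E\psi(U)=\beta\,\E\frac1{1+\xi^2}\ge\frac\beta{2\kappa^2}.
\]
Since $(1+\psi)^{-1}\le1-\psi+2\psi^2$, it follows that
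\begin{equation}\label{lp}
\E\frac1{1+\psi(U)}\le1-\frac\beta{4\kappa^2}.
\end{equation}

Let
\[
a:=\frac{n\beta}{8\kappa^2}=\frac{n^{1/10}}{64\log^4n},\qquad D:=\Big\{x:\prod_j\big(1+\psi(x_j)\big)\ge e^a\Big\}.
\]
By \eqref{lp} and Markov's inequality, $\Lambda(\R^n\setminus D)\le e^{-a}$. With \eqref{laplace}, this gives the first claim.

Now let $r_+\le r\le n$. The Gaussian measure with mean $y$ and covariance $(r^2/n)\mathrm{Id}$ has variance at least $\ell^2$ in each coordinate. By \eqref{gs}, it gives $D$ mass at most $e^{1-a}$. On $B(y,r)$, its density is at least $(c\sqrt n\,\omega_nr^n)^{-1}$. Hence $\lambda^n(D\cap B(y,r))\le cne^{-a}\omega_sr^s$.
\end{proof}

\begin{lemma}\label{measure}
There is a probability measure $\nu\le(5/V)\lambda^n$ such that
\begin{equation}\label{growth}
\nu\big(B(y,r)\big)\le10\,\omega_sr^s/A,\qquad y\in\R^n,\ r>0,
\end{equation}
and with the following property. If $Y$ has law $\nu$, $G$ is an independent standard Gaussian vector, and $\sigma:=n^{-39/50}$, then
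\[
\Prb(Y+\sigma G\notin Q)\le n^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $K$ be the set of all $x\in D$ with $n-2\le\|x\|_1\le n-1$ such that
\[
\#\{j:|x_j|\le1/20\}\le n/10,\qquad\#\{j:|x_j|\le n^{-1/2}\}\le2\sqrt n .
\]
By Chernoff's bound, the two counting conditions fail on a set of $\Lambda$-measure at most $2e^{-\sqrt n/3}$. Together with \eqref{laplace} and Lemma \ref{large}, this gives
\[
\lambda^n(K)=\big(e^{-1}-e^{-2}+o(1)\big)V\ge V/5 .
\]
Let $\nu$ be the uniform distribution on $K$.

For $r>n$, inequality \eqref{growth} is trivial. For $r_+\le r\le n$, it follows from Lemma \ref{large}. Let $r\le r_+$, and suppose that $B:=B(y,r)$ contains a point $z\in K$. For $x\in B$, the sign vectors of $x$ and $z$ differ in at most $n/10+1600r_+^2\le n/4$ coordinates. Thus, at almost every point of $B\cap\{\|x\|_1=t\}$, the outer unit normal of the cross-polytope $\{\|x\|_1\le t\}$ has inner product at least $1/2$ with the unit vector $u:=\operatorname{sign}(z)/\sqrt n$, where $\operatorname{sign}0:=1$.

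By convexity, the projection along $u$ is injective on these points. Hence $\Ha^s(B\cap\{\|x\|_1=t\})\le2\omega_sr^s$. The coarea formula gives $\lambda^n(K\cap B)\le2\omega_sr^s/\sqrt n$, and \eqref{growth} follows.

Finally, let $y\in K$. We have $\E|y_j+\sigma G_j|-|y_j|\le\sigma e^{-y_j^2/2\sigma^2}$. The second counting condition then gives
\[
\E\|y+\sigma G\|_1\le n-1+2\sqrt n\,\sigma+o(1)\le n-1/2 .
\]
The variance of $\|y+\sigma G\|_1$ is at most $n\sigma^2=n^{-14/25}$, and Chebyshev's inequality proves the last claim.
\end{proof}

\begin{proposition}[Lower bound]\label{lower}
For large $n$, we have $\omega_s\HC^s(Q)\ge c^{-1}A\log n$.
\end{proposition}

\begin{proof}
Suppose that finitely many balls $B_i=B(x_i,r_i)$ cover $Q$ and that $\sum_i\omega_sr_i^s\le LA$, where $1\le L\le\log n$. Then $r_i\le n$ for all $i$. Let $X:=Y+\sigma G$ be as in Lemma \ref{measure}. Its density is at most $5/V$.

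The balls with $r_i<r_-$ have total volume at most $\sqrt{2\pi}\,r_-LV$. By Lemma \ref{large}, the balls with $r_i>r_+$ cover a part of $Q$ of volume at most $V/n+n^{-2}LA$. Writing $I:=\{i:r_-\le r_i\le r_+\}$, we obtain
\begin{equation}\label{upper}
\Prb\Big(X\notin\bigcup_{i\in I}B_i\Big)\le n^{-1/200}.
\end{equation}
We now bound the same probability from below.

Let $\Delta:=n^{51/100}$. The event $|G|^2\ge n-\Delta$ fails with probability at most $e^{-\Delta^2/4n}$. For $i\in I$, put
\[
b_i:=\frac{\sigma^2}{r_i^2}\in\big[n^{-49/25},n^{-77/50}\big],\qquad R_i:=r_i\sqrt{1-b_i(n-\Delta)} .
\]
If $|G|^2\ge n-\Delta$ and $y+\sigma G\in B_i$, then $G$ lies in the half-space
\[
H_i(y):=\{z:|y-x_i|^2+2\sigma z\cdot(y-x_i)\le R_i^2\}.
\]
Let $p_i(y)$ be its Gaussian measure. Solving the quadratic inequality for $|y-x_i|$, we find
\[
p_i(y)=\Prb\big(|y-x_i|\le R_i(g)\big),\qquad R_i(g):=R_i\exp\big(\operatorname{arsinh}(\sigma g/R_i)\big),
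\]
where $g$ is a standard Gaussian variable.

The function $\operatorname{arsinh}$ is odd, and $|\operatorname{arsinh}u|\le|u|$. Also $\sigma^2/R_i^2\le b_i(1+2b_in)$. Therefore
\[
\E R_i(g)^s\le R_i^s\exp\Big(\frac{s^2\sigma^2}{2R_i^2}\Big)\le r_i^s\exp\Big(\frac{nb_i}2\big(\Delta+2b_in^2\big)\Big)\le2r_i^s .
\]
By \eqref{growth}, $\int\sum_{i\in I}p_i\dd\nu\le20L$.

Furthermore, $p_i(y)\ge1/4$ implies $|y-x_i|\le R_i(1)$. Since $n\sqrt{b_i}\ge n^{1/50}$,
\[
R_i(1)^s\le r_i^s\exp\Big(n\sqrt{2b_i}-\frac{n^2b_i}4\Big)\le r_i^s\exp\big(-n^{1/50}\big).
\]
Using \eqref{growth} again, together with Markov's inequality, we find a set of points $y$ of $\nu$-measure at least $1/2$ on which
\[
\max_{i\in I}p_i(y)<1/4,\qquad\sum_{i\in I}p_i(y)\le80L .
\]

For such $y$, each $H_i(y)$ is disjoint from an open symmetric slab of Gaussian measure $1-2p_i(y)\ge e^{-4p_i(y)}$. By Theorem \ref{sidak}, $G$ avoids all the $H_i(y)$ with probability at least $e^{-320L}$. Comparison with \eqref{upper} gives
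\[
\tfrac12e^{-320L}\le n^{-1/200}+e^{-n^{1/50}/4},
\]
and hence $L\ge c^{-1}\log n$.
\end{proof}

\begin{theorem}\label{log}
The optimal constant in \eqref{gustin} satisfies
\[
c^{-1}\log n\le g_n\le c\log n,\qquad n\ge2 .
\]
\end{theorem}

\begin{proof}
Apply Lemma \ref{flow} to the outer parallel sets of $E$ at small distances. They are smooth and contain $\overline E$, and their surface areas tend to $\Ha^s(\partial E)$. Proposition \ref{round}(iii), applied to $\overline E$, gives the upper bound.

For large $n$, the lower bound follows from Proposition \ref{lower} by approximating $Q$ from outside with smooth convex bodies. For the remaining $n$, it suffices to note that $g_n>0$.
\end{proof}

\begin{rem}
Since $\partial Q$ is polyhedral, $\omega_s\HC^s(\partial Q)\le A$. For $s=n-1$, the best constants in Theorem \ref{main} and Corollary \ref{domain} thus lie between $c^{-1}\log n$ and $cn^5$. We have not determined their exact order.
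\end{rem}

\section{Dependence on the Choice of $C$}\label{s5}

Lemma \ref{cartan} and Proposition \ref{round}(i) hold in every norm. This gives an anisotropic boxing inequality that requires no regularity of the boundary.

\begin{theorem}\label{aniso}
Let $C\subseteq\R^n$ be an origin-symmetric convex body with nonempty interior, let $E$ be bounded and open, and let $s\in[1,n-1]$. Then, for every $r>0$,
\[
\lambda^n(C)\,\HC^s_C(\overline E)\le c\,sn\log^2(2n)\,\frac{\lambda^n(\partial E\oplus rC)}{r^{n-s}} .
\]
\end{theorem}

\begin{proof}
Put $T:=\partial E\oplus rC$, and let $x\in\overline E$. A segment from $x$ to a point outside $E$ meets $\partial E$, so $B_C(x,r)\subseteq E\cup T$. By continuity, there is $t>r$ such that $E\cup T$ fills exactly half of the volume of $B:=B_C(x,t)$. Partition $B$ into
\[
S_1:=(B\cap E)\setminus T,\qquad S_2:=B\setminus(E\cup T),\qquad S_3:=B\cap T .
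\]
In the norm of $C$, the sets $S_1$ and $S_2$ have distance at least $2r$, and $B$ has diameter $2t$. One of $S_1$ and $S_3$ fills at least a quarter of $B$. If it is $S_1$, we apply Theorem \ref{iso}. In either case,
\[
\lambda^n(B\cap T)\ge\frac r{4t}\,t^n\lambda^n(C)\ge\frac14\,r^{n-s}t^s\lambda^n(C).
\]
Thus the measure
\[
\mu:=\frac4{r^{n-s}\lambda^n(C)}\,\lambda^n|_T
\]
satisfies $\mu(B_C(x,t))\ge t^s$. Lemma \ref{cartan} and Proposition \ref{round}(i) complete the proof.
\end{proof}

Letting $r\to0_+$ and using \eqref{frys}, we obtain the anisotropic form of \eqref{gustin}.

\begin{corollary}
If, in addition, $\partial E$ is $(n-1)$-rectifiable with unit normal $\nu_E$, and $h_C$ is the support function of $C$, then
\[
\lambda^n(C)\,\HC^{n-1}_C(\overline E)\le cn^2\log^2(2n)\int_{\partial E}h_C(\nu_E)\dd\Ha^{n-1}.
\]
\end{corollary}

\begin{thebibliography}{99}
\bibitem{AHMW} N. Alon, S. Hanneke, S. Moran, T. Waknine, Uniform convergence at optimal rate and scale, arXiv:2610.24336.
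\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.
\bibitem{AS} L. Ambrosio, H. M. Soner, Level set approach to mean curvature flow in arbitrary codimension, J. Differential Geom. 43 (1996).
\bibitem{AN} S. Avvakumov, A. Nabutovsky, Boxing inequalities in Banach spaces and Riemannian manifolds, arXiv:2304.02709.
\bibitem{Br} D. Braess, Morse-Theorie f\"ur berandete Mannigfaltigkeiten, Math. Ann. 208 (1974).
\bibitem{CF} A. C\'ordoba, R. Fefferman, A geometric proof of the strong maximal theorem, Ann. of Math. 102 (1975).
\bibitem{DF} M. Dyer, A. Frieze, Computing the volume of convex bodies: a case where randomness provably helps, Proc. Sympos. Appl. Math. 44 (1991).
\bibitem{Fe} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.
\bibitem{Fr} F. Fry\v s, Anisotropic Minkowski content for countably $\Ha^k$-rectifiable sets, arXiv:2601.22681.
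\bibitem{Gu} W. Gustin, Boxing inequalities, J. Math. Mech. 9 (1960).
\bibitem{He} O. Hershkovits, Isoperimetric properties of the mean curvature flow, arXiv:1406.7822.
\bibitem{Hu} G. Huisken, Asymptotic behavior for singularities of the mean curvature flow, J. Differential Geom. 31 (1990).
\bibitem{Il} T. Ilmanen, Elliptic regularization and partial regularity for motion by mean curvature, Mem. Amer. Math. Soc. 108 (1994), no. 520.
\bibitem{LST} J. Langford, J. Shawe-Taylor, PAC-Bayes \& margins, Adv. Neural Inf. Process. Syst. 15 (2002).
\bibitem{LLNR} Y. Liokumovich, B. Lishak, A. Nabutovsky, R. Rotman, Filling metric spaces, Duke Math. J. 171 (2022).
\bibitem{LS} L. Lov\'asz, M. Simonovits, Random walks in a convex body and an improved volume algorithm, Random Structures Algorithms 4 (1993).
\bibitem{Ro} C. A. Rogers, A note on coverings, Mathematika 4 (1957).
\bibitem{Sc} F. Schulze, Optimal isoperimetric inequalities for surfaces in any codimension in Cartan--Hadamard manifolds, arXiv:1802.00226.
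\bibitem{Sh} J.-P. Sha, $p$-convex Riemannian manifolds, Invent. Math. 83 (1986).
\bibitem{Si} Z. \v Sid\'ak, Rectangular confidence regions for the means of multivariate normal distributions, J. Amer. Statist. Assoc. 62 (1967).
\bibitem{SS} E. M. Stein, J.-O. Str\"omberg, Behavior of maximal functions in $\R^n$ for large $n$, Ark. Mat. 21 (1983).
\bibitem{To} Y. Tonegawa, \emph{Brakke's Mean Curvature Flow: An Introduction}, Springer, 2019.
\end{thebibliography}

\end{document}
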